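# Approximation Schemes for First-Order Problems in Minor-Free Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baker's technique gives approximation schemes for covering and packing problems on graphs with an excluded minor, as long as each constraint reaches across a bounded number of edges. In the metric versions of these problems, edges have arbitrary lengths and the radius is part of the input. Filtser and Le asked whether the metric versions have polynomial-time approximation schemes on minor-free graphs, when the radius may be missed by a factor $1+\varepsilon$.

We answer this question positively, by a deterministic and efficient scheme. It applies to every vertex-weighted problem given by a negation-free first-order sentence about distances, with any fixed number of unrelated radii. The proof evaluates sentences in a min-max semiring and uses a locality argument that preserves the polarity of all literals. We also show that the theorem fails for exact distances, for unknown sets of mixed polarity, and for 1-planar graphs.

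## 1 Introduction

Baker's layering technique [2] yields polynomial-time approximation schemes (PTAS) for problems such as dominating set and independent set in planar graphs. Logic explains much of its scope. Dawar, Grohe, Kreutzer and Schweikardt [9] obtained a PTAS, on every class with an excluded minor, for each problem defined by a first-order sentence in which the unknown set occurs with only one polarity. Dvořák [11] made these schemes *efficient*, in the sense that the exponent of the running time does not depend on the precision.

These results measure distance by counting edges. In the *metric Baker problems*, edges have lengths and a radius $\rho$ is given with the input. One looks for a lightest set that has every vertex within distance $\rho$ (a *$\rho$-dominating set*), or for a heaviest set with pairwise distances at least $\rho$ (a *$\rho$-independent set*). Under the Exponential Time Hypothesis, these problems have no efficient PTAS even on planar graphs [15]. One therefore studies *bicriteria* schemes, which may miss both the optimal weight and the radius by a factor $1\pm\varepsilon$.

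For planar graphs, this line of work starts with Eisenstat, Klein and Mathieu [12]. Fox-Epstein, Klein and Schild [15] obtained efficient schemes from an embedding into graphs of bounded treewidth with small additive error. Such embeddings also exist for apex-minor-free graphs [7], but not for $K_6$-minor-free graphs [8]. For general minor-free graphs, Filtser and Le gave a quasi-polynomial scheme [13], which they later improved to time $n^{\tilde O(\varepsilon^{-2}(\log\log n)^3)}$ [14]. They asked whether a PTAS exists [14, Question 3], and to our knowledge this has remained open. Recent work in neighbouring directions concerns domination with exact radius [5] and model checking for logics with shortest-path predicates [6].

We settle the question as a special case of a meta-theorem, which appears to be new even for planar graphs. Our results are as follows.

1. On every class with an excluded minor, each vertex-weighted problem defined by a negation-free first-order sentence about distances has a deterministic efficient bicriteria approximation scheme. The sentence may involve several unknown sets, and several radii of arbitrary ratio.
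2. In particular, weighted $\rho$-dominating set and weighted $\rho$-independent set have such schemes.
3. Unless $\mathrm P=\mathrm{NP}$, result (1) fails if distances must be met exactly, if an unknown set may occur with both polarities, or if the input graphs are merely 1-planar.

The method comes from the work of Bizière, Grädel and Naaf [3] on locality in semiring semantics. They show that quantifiers can be split into close and far cases without negating any literal, so that the resulting equivalences hold in all min-max semirings, and they pass between these semirings and Boolean semantics by threshold homomorphisms. This suits approximate distances well. A distance estimate has no usable negation, but its one-sided errors remain one-sided under minima and maxima. Their normal form presupposes a single Gaifman graph, whereas our literals have several ranges and are estimated differently in different parts of the graph. We therefore carry out the splitting directly, in a tree whose leaves are copies of vertices.

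We rely on two known structural results, the shortcut partitions of Chang et al. [7] and Dvořák's Baker game [11]. The idea of making few copies of each vertex is taken from thin overlays [10] and clan embeddings [13]. Estimating a distance through a single small cluster on a shortest path follows [4, 7].

Section 2 defines the logic, and Section 3 proves (3). The main result (1) occupies Section 4, and (2) is derived in Section 5.

## 2 Semiring Semantics for Distances

Graphs $G=(V,E)$ are finite and connected, with positive rational edge lengths and shortest-path metric $d$. We fix finitely many *colour symbols*, $q\ge1$ *radius symbols*, and two finite sets $\mathcal X,\mathcal Y$ of *unknowns*. An *instance* consists of a graph, a subset of $V$ for each colour, a positive rational for each radius, and a weight function $w_Z\colon V\to\mathbb Q_{\ge0}$ for each unknown $Z$. We write $N$ for its encoding length.

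**Definition 2.1 (Metric sentence).** A *metric sentence* is built by $\wedge,\vee,\exists,\forall$ from the literals
$$x=y,\quad x\ne y,\quad Cx,\quad \neg Cx,\quad Xx,\quad \neg Yx,\quad d(x,y)\le\rho,\quad d(x,y)\ge\rho,$$
where $C$ is a colour, $\rho$ is a radius, $X\in\mathcal X$ and $Y\in\mathcal Y$.

A *solution* $S$ assigns a set $S(Z)\subseteq V$ to each unknown. We put
$$\operatorname{cost}(S)=\sum_{X\in\mathcal X}\ \sum_{v\in S(X)}w_X(v),\qquad \operatorname{profit}(S)=\sum_{Y\in\mathcal Y}\ \sum_{v\in S(Y)}w_Y(v).$$

To measure how well a solution satisfies a sentence, we use semiring semantics [17] in the min-max semiring $([0,\infty],\min,\max,\infty,0)$.

**Definition 2.2 (Stretch).** The literal $d(u,v)\le\rho$ has the value $d(u,v)/\rho$. The literal $d(u,v)\ge\rho$ has the value $\rho/d(u,v)$, which is $\infty$ for $u=v$. Any other literal has the value $0$ if it is true and $\infty$ if it is false. We evaluate $\vee,\exists$ by minima and $\wedge,\forall$ by maxima. The resulting value $[\![\varphi]\!]_S$ of a sentence $\varphi$ is the *stretch* of $S$. A solution is *feasible* if its stretch is at most $1$.

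For $0<s<\infty$, let $\chi_s(t)$ be the truth value of $t\le s$. This is a homomorphism into the Boolean semiring, so it commutes with the evaluation of formulae. Hence $[\![\varphi]\!]_S\le s$ holds precisely if $\varphi$ is true when upper bounds $\rho$ are read as $s\rho$ and lower bounds $\rho$ are read as $\rho/s$. In particular, feasibility is ordinary truth. Since $\min$ and $\max$ are idempotent and distribute over each other, passing to prenex form does not change the stretch.

**Example 2.3.** The two metric Baker problems are defined by
$$\forall x\exists y\,(Xy\wedge d(x,y)\le\rho)\qquad\text{and}\qquad\forall x\forall y\,(\neg Yx\vee\neg Yy\vee x=y\vee d(x,y)\ge\rho).$$
The following sentence requires each client either to pay a penalty or to be close to a depot that is in turn close to a hub:
$$\forall x\,\Big(\neg\mathrm{Client}\,x\vee X_0x\vee\exists y\exists z\,\big(X_1y\wedge X_2z\wedge d(x,y)\le\rho_1\wedge d(y,z)\le\rho_2\big)\Big).$$
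Upper and lower bounds can be mixed. For instance, we may ask that every vertex has two centres within distance $\rho_1$ which are at least $\rho_2$ apart.

## 3 Counterexamples Against Stronger Schemes

We first explain why the main theorem takes the form it does. Recall that vertex cover has no PTAS unless $\mathrm P=\mathrm{NP}$ [19].

**Proposition 3.1 (Exact distances).** *There is a metric sentence with $\mathcal X=\{X\}$ and $\mathcal Y=\varnothing$ for which finding a cheapest feasible solution has no PTAS on planar graphs, unless $\mathrm P=\mathrm{NP}$.*

*Proof.* Let $F$ be a graph on $\{1,\dots,n\}$, and put $\alpha_i=i/(n+1)$. Start with two vertices $p,p'$. For each $i$, attach one leaf to $p$ and one to $p'$, both by an edge of length $2-\alpha_i$. For each pair $i\le j$ with $i=j$ or $ij\in E(F)$, add a vertex $e_{ij}$, joined to $p$ with length $1+\alpha_i$ and to $p'$ with length $1+\alpha_j$. The resulting graph is planar.

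The only leaves at distance exactly $3$ from $e_{ij}$ are the $i$-th leaf of $p$ and the $j$-th leaf of $p'$. So $e_{ij}$ and $e_{ll}$ have a common leaf at distance exactly $3$ if, and only if, $l\in\{i,j\}$. With colours for the three kinds of vertices and with $\rho=3$, a metric sentence can thus say that $\{l:e_{ll}\in X\}$ is a vertex cover of $F$. Take unit weights. ∎

**Proposition 3.2 (Mixed polarity).** *If literals $\neg Xx$ with $X\in\mathcal X$ are permitted, then for some sentence it is NP-hard to distinguish planar instances with a feasible solution from those where all solutions have stretch at least $2$.*

*Proof.* Use unit lengths, and say that $X_1,X_2,X_3$ cover $V$ and are $2$-independent. A solution of stretch below $2$ is feasible and yields a proper 3-colouring. Planar 3-colourability is NP-hard [16]. ∎

Baker's technique also applies to 1-planar graphs [18], but this does not survive the introduction of edge lengths.

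**Proposition 3.3 (No excluded minor).** *There is a metric sentence without a bicriteria PTAS on 1-planar graphs, unless $\mathrm P=\mathrm{NP}$.*

*Proof.* Draw an arbitrary connected graph $F$. Subdivide each edge into a path of total length $1$ whose edges are crossed at most once, and give colour $C$ to the original vertices. Consider
$$\forall x\forall y\,(\neg Cx\vee\neg Cy\vee x=y\vee d(x,y)\ge2\vee Xx\vee Xy).$$
A solution has stretch below $2$ precisely if it is feasible, and this means that it contains a vertex cover of $F$. ∎

## 4 Approximation Schemes for Minor-Free Metrics

**Theorem 4.1.** *For every $h$ there is a deterministic algorithm with the following specification. It receives a metric sentence $\varphi$, a rational $\varepsilon\in(0,1]$, and an instance whose graph is $K_h$-minor-free. It either reports correctly that no feasible solution exists, or returns a solution $S$ of stretch at most $1+\varepsilon$ such that*
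$$\operatorname{cost}(S)-\operatorname{profit}(S)\ \le\ (1+\varepsilon)\operatorname{cost}(S^*)-(1-\varepsilon)\operatorname{profit}(S^*)$$
*for every feasible solution $S^*$. Its running time is $f(\varphi,\varepsilon)\cdot N^{O(1)}$, where $f$ is computable and the exponent is independent of $\varphi$ and $\varepsilon$.*

Minimisation problems are the case $\mathcal Y=\varnothing$, and maximisation problems the case $\mathcal X=\varnothing$.

The proofs in [9, 11] do not apply here, because one distance literal can span arbitrarily many edges. Contracting small clusters shortens the relevant paths, but it causes an error in every cluster along a path, and it destroys the information needed for smaller radii. We use the contracted graph only to decide where to cut. Each distance is then estimated through a single vertex of $G$.

Throughout, $\varphi=Q_1x_1\dots Q_kx_k\,\psi$ is in prenex form. A quantity is *bounded* if it is at most a computable function of $h$, $\varphi$ and $\varepsilon$.

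### 4.1 Toolbox

**Shortcuts.** For a partition of $V$ into connected *clusters*, let $[u]$ be the cluster of $u$. The *cluster graph* is the unweighted graph obtained by contracting all clusters. It is a minor of $G$.

**Theorem 4.2 (Chang et al. [7, Theorem 1.2]).** *For every $h$ there is an integer $c_h\ge1$ such that every $K_h$-minor-free graph has, for every $\Delta>0$, a partition into connected clusters of diameter at most $\Delta$ with the following property. For all $u,v$, the cluster graph contains a path from $[u]$ to $[v]$ with at most $c_h\lceil d(u,v)/\Delta\rceil$ edges, all of whose clusters meet a shortest $u$–$v$ path of $G$.*

The construction in [7] runs in polynomial time (see also [4]). We fix one such path for each pair $u,v$ and call it their *witness*. Witnesses are used only in the analysis.

**The Baker game.** A *layering* of a graph is a map $\lambda$ from its vertices to $\mathbb Z$ that changes by at most $1$ along each edge. The Baker game is played on a graph, for a given sequence $L_1,L_2,\dots$ of positive integers. In round $i$, Destroyer either deletes a vertex or presents a layering $\lambda$ of the current graph. In the latter case, his opponent picks an interval $J$ of at most $L_i$ integers, and the game continues on the subgraph induced by $\lambda^{-1}(J)$.

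**Theorem 4.3 (Dvořák [11]).** *For every $h$ and every computable sequence $(L_i)$, one can compute a number $t$ such that Destroyer can reach the empty graph within $t$ rounds from every $K_h$-minor-free graph. On $n$-vertex graphs, his moves can be computed in time $O(n^2)$, with a constant depending only on $h$ and the sequence.*

**Optimisation.** The last step of our algorithm uses the optimisation version of Courcelle's theorem.

**Theorem 4.4 (Arnborg, Lagergren, Seese [1]).** *Given a monadic second-order formula $\vartheta$ with free set variables, a structure of treewidth at most $2$, and a rational weight function for each free variable, one can find a satisfying assignment of minimum total weight, or decide that there is none. The running time is a computable function of $\vartheta$ times a fixed polynomial in the input length.*

**Clustering.** The Clustering Lemma of [3] groups points so that the gaps between groups dominate their diameters. We need the same for radii, on a logarithmic scale.

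**Lemma 4.5 (Clustering).** *Let $F\colon\mathbb N\to\mathbb N_{>0}$ be computable, and let $\rho_1\ge\dots\ge\rho_q>0$. One can compute an integer $\beta\ge1$, bounded computably in terms of $F$ and $q$, and split the radii into consecutive groups $1,\dots,m$ with the following property. If $R_g$ and $r_g$ are the largest and smallest radius in group $g$, then $R_g\le\beta r_g$ for all $g$, and $r_g\ge F(\beta)R_{g+1}$ for $g<m$.*

*Proof.* Let $\gamma_0=1$ and $\gamma_{e+1}=\gamma_e+F(\gamma_e^q)$. One of the $q$ disjoint intervals $(\gamma_e,\gamma_{e+1}]$ with $e<q$ contains none of the $q-1$ ratios $\rho_i/\rho_{i+1}$. For this $e$, cut the sequence wherever the ratio exceeds $\gamma_e$, and put $\beta=\gamma_e^q$. ∎

**Copying.** Let $A$ be a finite set with a map $a\mapsto\hat a$ to $V$. We call $a$ a *copy* of $\hat a$. An *extension system* consists of sets $\mathcal A_j\subseteq A^j$ of *admissible* tuples, for $0\le j\le k$, such that

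- the empty tuple is admissible, and
- for $j<k$, every $\bar a\in\mathcal A_j$ and every $v\in V$, some copy $a$ of $v$ satisfies $(\bar a,a)\in\mathcal A_{j+1}$.

Let $K$ be totally ordered, and let $Q=(Q_1,\dots,Q_k)$ be a sequence of operators $\min$ and $\max$. For $f\colon V^k\to K$, let $Qf$ be the value of $Q_1v_1\dots Q_kv_k\,f(\bar v)$. For $f'\colon\mathcal A_k\to K$, define $Qf'$ in the same way, with $Q_j$ ranging over those $a_j$ for which $(a_1,\dots,a_j)$ is admissible.

The next lemma is a one-sided form of the back-and-forth argument for fully idempotent semirings in [3].

**Lemma 4.6 (Copying).** *If $f'(a_1,\dots,a_k)\le f(\hat a_1,\dots,\hat a_k)$ on $\mathcal A_k$, then $Qf'\le Qf$. The same holds with $\ge$ in both places.*

*Proof.* Let $f_j$ and $f'_j$ result from applying the last $k-j$ operators. We show $f'_j(\bar a)\le f_j(\hat a_1,\dots,\hat a_j)$ on $\mathcal A_j$ by downward induction. By the hypothesis for $j+1$, the value $f'_j(\bar a)$ is at most the result of applying $Q_{j+1}$ to the values $f_{j+1}(\hat a_1,\dots,\hat a_j,\hat a)$, where $a$ ranges over the admissible extensions of $\bar a$. Here $\hat a$ runs through all of $V$, and repetitions are irrelevant by idempotence. So this result is $f_j(\hat a_1,\dots,\hat a_j)$. The case $\ge$ is symmetric. ∎

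### 4.2 Proof of the Main Theorem

The combinatorial work is contained in the following proposition, whose three parts are proved in Sections 4.3 to 4.5.

**Proposition 4.7.** *In the time allowed by Theorem 4.1, one can compute a non-empty list, of bounded length, of structures $\mathfrak T$ of treewidth at most $2$. Each of them contains a set $A$ of copies, with at least one copy of every vertex, and the following holds.*

1. *For each $v\in V$, the average number of copies of $v$ over the list is at most $1+\varepsilon$.*
2. *Each $\mathfrak T$ has an extension system $(\mathcal A_j)_{j\le k}$, defined in $\mathfrak T$ by first-order formulae of bounded length.*
3. *For each equality, inequality or distance literal $L(x,y)$ there is a first-order formula $L^{\mathfrak T}(x,y)$ of bounded length such that, for all entries $a,b$ of a tuple in $\mathcal A_k$,*
$$[\![L(\hat a,\hat b)]\!]\le1\ \Longrightarrow\ \mathfrak T\models L^{\mathfrak T}(a,b)\ \Longrightarrow\ [\![L(\hat a,\hat b)]\!]\le1+\varepsilon.$$

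*The formulae are computed along with the structures.*

*Proof of Theorem 4.1.* Consider a structure $\mathfrak T$ from the list. Give each copy $a$ the colours and weights of $\hat a$, and mark $a$ as *sole* if it is the only copy of $\hat a$. A *solution on $\mathfrak T$* assigns a set of copies to each $X\in\mathcal X$ and a set of sole copies to each $Y\in\mathcal Y$.

Let $\psi^{\mathfrak T}$ arise from $\psi$ by replacing each binary literal $L$ with $L^{\mathfrak T}$. Let $\varphi^{\mathfrak T}$ be $Q_1x_1\dots Q_kx_k\,\psi^{\mathfrak T}$, with the $j$-th quantifier relativised to $(x_1,\dots,x_j)\in\mathcal A_j$. By Theorem 4.4, we find a solution $S'$ on $\mathfrak T$ that satisfies $\varphi^{\mathfrak T}$ and minimises cost minus profit, if there is one. We take the best $S'$ over the whole list and return its projection $S$, where $S(Z)=\{\hat a:a\in S'(Z)\}$. If no $S'$ exists, we report that there is no feasible solution.

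We first bound the stretch of $S$. Fix $\bar a\in\mathcal A_k$. Whenever the translation of a literal of $\psi$ holds at $\bar a$ under $S'$, the literal has value at most $1+\varepsilon$ at the projected tuple under $S$. For binary literals this is part (3), and for colours and literals $Xx$ it is immediate. For $\neg Yx$ it holds because $S'(Y)$ contains only sole copies. As $\psi$ is a positive combination of literals, the truth of $\psi^{\mathfrak T}(\bar a)$ implies $\chi_{1+\varepsilon}([\![\psi(\hat a_1,\dots,\hat a_k)]\!]_S)$. The Copying Lemma, applied to truth values, gives $[\![\varphi]\!]_S\le1+\varepsilon$. Moreover, $\operatorname{cost}(S)\le\operatorname{cost}(S')$ and $\operatorname{profit}(S)=\operatorname{profit}(S')$.

Now let $S^*$ be feasible. Lift it to each $\mathfrak T$ by assigning to $X$ all copies of vertices in $S^*(X)$, and to $Y$ all sole copies of vertices in $S^*(Y)$. If a literal has value at most $1$ under $S^*$ at the projection of an admissible $k$-tuple, then its translation holds at that tuple under the lift. By the Copying Lemma in the other direction, with $\chi_1$, the lift satisfies $\varphi^{\mathfrak T}$. In particular, a negative report is correct.

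By part (1), each vertex has more than one copy in at most an $\varepsilon$-fraction of the list. Hence the lifts have average cost at most $(1+\varepsilon)\operatorname{cost}(S^*)$ and average profit at least $(1-\varepsilon)\operatorname{profit}(S^*)$. For some lift, cost minus profit is at most its average, and $S'$ is at least as good as this lift. ∎

### 4.3 The Tree of Copies

**Constants.** For an integer $\beta\ge1$, let
$$\ell=c_h\lceil12\beta/\varepsilon\rceil,\qquad \mu=3^k\ell,\qquad W_i=2^{i+1}\mu\lceil2q/\varepsilon\rceil\quad(i\ge1).$$
Let $t$ be given by Theorem 4.3 for the sequence $L_i=W_i+2\mu+2\ell$, and put $F(\beta)=\lceil12/\varepsilon\rceil(W_t+2\mu)$.

We apply the Clustering Lemma to this function $F$. This fixes $\beta$, hence all the constants above, and the groups $1,\dots,m$. Put $R_{m+1}=r_m/F(\beta)$ and $\Delta_g=\varepsilon r_g/12$. For all $g\le m$ we then have
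$$R_g\le(12\beta/\varepsilon)\,\Delta_g\qquad\text{and}\qquad(W_t+2\mu)\,R_{g+1}\le\Delta_g. \tag{$*$}$$

Let $H_g$ be the cluster graph from Theorem 4.2 for $\Delta_g$. If $d(u,v)\le R_g$, then the witness for $u,v$ in $H_g$ has at most $\ell$ edges.

**Construction.** A *shift vector* consists of numbers $s_{g,i}\in\{0,\dots,W_i-1\}$ for $g\le m$ and $i\le t$. For each shift vector we build a rooted tree. Every inner node $\nu$ has a non-empty set $U_\nu\subseteq V$ and a *stage* $(g,i)$, and we say that $\nu$ belongs to group $g$. The root has the set $V$ and stage $(1,1)$.

If $g=m+1$, then $\nu$ is *terminal*. It has one leaf for each $v\in U_\nu$, and this leaf is a copy of $v$.

If $g\le m$, then $\nu$ is *branching*. It carries a position $H_\nu$ at the beginning of round $i$ of a Baker game on $H_g$. For $i=1$, a new game starts with $H_\nu=H_g$. Destroyer's move determines a function $\lambda_\nu\colon U_\nu\to\mathbb Z$ and a partition of $\mathbb Z$ into intervals $I_c$, called *cores*. The *window* $J_c$ is $I_c$ extended by $\mu$ on both sides. The node $\nu$ has a child $c$ with the set $\lambda_\nu^{-1}(J_c)$ whenever this set is non-empty. Writing $s=s_{g,i}$, there are two cases.

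- **Layer node.** Destroyer presents a layering $\lambda$. We put $\lambda_\nu(u)=\lambda([u])$ and $I_c=(s+cW_i,\ s+(c+1)W_i]$ for $c\in\mathbb Z$. The child $c$ has stage $(g,i+1)$. Its position results from answering with $J_c$ extended by a further $\ell$ on both sides, which is an interval of $L_i$ integers.

- **Portal node.** Destroyer deletes a cluster $z$. We choose a *portal* $p_\nu\in z$ and put $\lambda_\nu(u)=\lceil d(u,z)/R_{g+1}\rceil$, where $d(u,z)$ is the distance from $u$ to the set $z$. With $\theta=\mu+1+s$, the cores are $I_0=(-\infty,\theta]$ and $I_1=(\theta,\infty)$. The *inner child* $0$ has stage $(g+1,1)$. The *outer child* $1$ has stage $(g,i+1)$ and position $H_\nu-z$.

Intuitively, vertices very close to the portal need no further information at the current scale, so they pass to the next one. The remaining vertices are too far from $z$ for the deletion to affect their finer distances.

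For a branching node $\nu$ of group $g$, let $Z_\nu$ be the set of clusters deleted at its proper ancestors in group $g$.

**Lemma 4.8.** *The construction is well defined. For every branching node $\nu$ of stage $(g,i)$, we have $i\le t$ and the following properties.*

- **(a)** *$d(u,z)>R_{g+1}$ for all $u\in U_\nu$ and $z\in Z_\nu$.*
- **(b)** *If $u,v\in U_\nu$ and $d(u,v)\le R_g$, then their witness in $H_g$ lies in $H_\nu$ or contains a cluster of $Z_\nu$.*
- **(c)** *If $\nu$ is a portal node and $u$ is in the set of its inner child, then $d(u,p_\nu)\le2\Delta_g$.*

*Proof.* We prove (a) and (b) by induction on $i$. Both are trivial for $i=1$. Together they imply, by taking $v=u$, that $[u]\in H_\nu$ for all $u\in U_\nu$. So $\lambda_\nu$ is defined, and $H_\nu$ is non-empty, which forces $i\le t$.

Consider the child $c$ of a layer node. The set $Z_\nu$ does not change. A witness in $H_\nu$ that starts at a cluster with layer in $J_c$ and has at most $\ell$ edges stays within $J_c$ extended by $\ell$. So (a) and (b) are inherited.

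For the outer child of a portal node, (b) is inherited because the deleted cluster $z$ is added to $Z_\nu$. Its vertices satisfy $\lambda_\nu(u)>\theta-\mu\ge1$, so $d(u,z)>R_{g+1}$, which gives (a).

The vertices of the inner child satisfy $\lambda_\nu(u)\le\theta+\mu\le W_t+2\mu$. By $(*)$ we have $d(u,z)\le\Delta_g$. Since $z$ has diameter at most $\Delta_g$, (c) follows. ∎

As $W_i\ge4\mu$, every integer lies in one or two windows of a given node. A path from the root to a leaf contains at most $mt$ branching nodes. Thus the tree has bounded depth, and every vertex has between $1$ and $2^{mt}$ copies. The number of shift vectors is bounded too, so all trees can be built in the required time.

*Proof of Proposition 4.7(1).* Choose the shifts independently and uniformly. Build the tree by expanding nodes in the lexicographic order of their stages. The nodes of stage $(g,i)$ and their functions $\lambda_\nu$ depend only on earlier shifts.

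A given integer lies in two windows of such a node for at most $2\mu$ of the $W_i$ choices of $s_{g,i}$. Hence expanding this stage multiplies the expected number of unexpanded nodes containing $v$ by at most $1+2\mu/W_i\le1+2^{-i}\varepsilon/(2q)$. Since $m\le q$, the expected number of copies of $v$ is at most
$$\prod_{g\le m}\ \prod_{i\le t}\Big(1+\frac{2^{-i}\varepsilon}{2q}\Big)\ \le\ e^{\varepsilon/2}\ \le\ 1+\varepsilon.\qquad∎$$

**The structure $\mathfrak T$.** Its universe is the set of nodes, and $A$ is the set of leaves. There are two binary relations: the parent relation, and a relation that links the children $c$ and $c+1$ of a branching node. The underlying graph consists of subgraphs of fans, glued at single vertices in a tree-like way, so its treewidth is at most $2$.

Unary predicates record the kind and the group of each node. They also record the following data for each leaf $a$ and each branching ancestor $\nu$, which is identified by its depth.

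- The *offsets* $\lambda_\nu(\hat a)-\theta^-$ and $\lambda_\nu(\hat a)-\theta^+$, truncated to $[-3\mu,3\mu]$. Here $(\theta^-,\theta^+]$ is the core of the child of $\nu$ above $a$, and its ends may be infinite.
- If $\nu$ is a portal node of group $g$, the number $D_\nu(a)=\lceil d(\hat a,p_\nu)/\Delta_g\rceil$. It is replaced by $\infty$ if it exceeds $\lceil12\beta/\varepsilon\rceil+6$.

Only a bounded number of predicates is needed. Since the depth is bounded, first-order formulae can access all ancestors of a leaf.

### 4.4 Close and Far

An admissible tuple must not place nearby vertices in different windows. Each new variable will either be close to an earlier one and share its window, or be far from all earlier ones. As in the classical locality proofs and in [3], the meaning of "close" shrinks with each quantifier. Put $\mu_j=3^{k-j}\ell$, so that $\mu_0=\mu$.

**Definition 4.9 (Admissible tuple).** A tuple $\bar a$ of $j\le k$ leaves is *admissible* if the following holds for every branching node $\nu$ and all entries $a,b$ of $\bar a$.

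- **(A1)** If $a$ is below the child $c$ of $\nu$, then $[\lambda_\nu(\hat a)-\mu_j,\ \lambda_\nu(\hat a)+\mu_j]\subseteq J_c$.
- **(A2)** If $a$ and $b$ are below different children of $\nu$, then $|\lambda_\nu(\hat a)-\lambda_\nu(\hat b)|>2\mu_j$.

*Proof of Proposition 4.7(2).* The empty tuple is admissible. Let $\bar a$ be admissible of length $j<k$, and let $v\in V$. We descend from the root through nodes whose sets contain $v$. At a branching node $\nu$, we distinguish two cases.

*Close.* Some entry $a$ of $\bar a$ below $\nu$ satisfies $|\lambda_\nu(v)-\lambda_\nu(\hat a)|\le2\mu_{j+1}$. We move to the child $c$ above $a$. Since $\mu_j=3\mu_{j+1}$, condition (A1) for $a$ shows that $J_c$ contains the interval of radius $\mu_{j+1}$ around $\lambda_\nu(v)$. For an entry $b$ below another child, (A2) gives
$$|\lambda_\nu(v)-\lambda_\nu(\hat b)|>2\mu_j-2\mu_{j+1}>2\mu_{j+1}.$$

*Far.* There is no such entry. We move to the child whose core contains $\lambda_\nu(v)$. Then (A1) holds for $v$ because $\mu\ge\mu_{j+1}$, and (A2) holds by the assumption of this case.

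The descent ends in a terminal node, where we take the copy of $v$. The conditions on the old entries have only become weaker, so the extended tuple is admissible.

It remains to define admissibility in $\mathfrak T$, for $j\ge1$. Condition (A1) compares offsets with thresholds in $[-\mu,\mu]$, so it can be read off the predicates. For (A2), first suppose that the two children are not consecutive. Then the two values differ by more than $W_i-2\mu\ge2\mu$, and the condition holds.

Otherwise, the link relation identifies the children as $c$ and $c+1$. Their cores have a common end $\theta$, and the offsets from $\theta$ are numbers $o\le\mu$ and $o'>-\mu$, respectively. If truncation changes one of them, then $o'-o\ge2\mu>2\mu_j$ both before and after truncation. So the stored offsets decide (A2) in all cases. ∎

### 4.5 Estimating Distances

We now show that the tree retains the distances within admissible tuples at all scales simultaneously.

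**Lemma 4.10 (Separation).** *Let $a,b$ be entries of an admissible $k$-tuple. If their lowest common ancestor $\nu$ is a branching node of group $g$, then $d(\hat a,\hat b)>R_{g+1}$.*

*Proof.* Write $u=\hat a$ and $v=\hat b$. By (A2), the values $\lambda_\nu(u)$ and $\lambda_\nu(v)$ differ by more than $2\ell$. If $\nu$ is a portal node deleting $z$, this gives $d(u,v)\ge|d(u,z)-d(v,z)|>R_{g+1}$.

Let $\nu$ be a layer node, and suppose that $d(u,v)\le R_{g+1}$. Every cluster on the witness for $u,v$ meets a shortest $u$–$v$ path, so it is within distance $R_{g+1}$ of $u$. By Lemma 4.8(a), none of these clusters is in $Z_\nu$. By Lemma 4.8(b), the witness lies in $H_\nu$. It has at most $\ell$ edges, so $\lambda_\nu(u)$ and $\lambda_\nu(v)$ differ by at most $\ell$, a contradiction. ∎

For leaves $a,b$ and $g\le m$, define
$$\delta_g(a,b)=\Delta_g\cdot\min_\nu\big(D_\nu(a)+D_\nu(b)\big),$$
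where $\nu$ ranges over the portal nodes of group $g$ above both $a$ and $b$. The empty minimum is $\infty$. By the triangle inequality, we always have $\delta_g(a,b)\ge d(\hat a,\hat b)$.

**Lemma 4.11.** *Let $a,b$ be entries of an admissible $k$-tuple, and let $g\le m$. If $d(\hat a,\hat b)\le R_g$, then $\delta_g(a,b)\le d(\hat a,\hat b)+6\Delta_g$.*

*Proof.* Write $u=\hat a$ and $v=\hat b$. By the Separation Lemma, the paths from the root to $a$ and $b$ do not part in a group $g'<g$, since this would give $d(u,v)>R_{g'+1}\ge R_g$. Every path from the root to a leaf visits all groups. So $a$ and $b$ have common ancestors in group $g$. Let $\nu$ be the lowest of these.

Suppose that $\nu$ is a portal node. Its outer child still belongs to group $g$, so one of the two leaves, say $a$, is below the inner child. By Lemma 4.8(c),
$$d(u,p_\nu)+d(p_\nu,v)\le d(u,v)+2d(u,p_\nu)\le d(u,v)+4\Delta_g.$$

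Suppose that $\nu$ is a layer node. All its children belong to group $g$, so $a$ and $b$ are below different children. By (A2), the witness for $u,v$ cannot lie in $H_\nu$. By Lemma 4.8(b), it contains a cluster $z\in Z_\nu$, deleted at some common ancestor $\nu'$ of group $g$. This cluster has diameter at most $\Delta_g$ and meets a shortest $u$–$v$ path. Hence
$$d(u,p_{\nu'})+d(p_{\nu'},v)\le d(u,v)+2\Delta_g.$$

In both cases we have found a common portal with a detour of at most $4\Delta_g$. By $(*)$, neither of its two labels was replaced by $\infty$. Rounding adds at most $2\Delta_g$. ∎

*Proof of Proposition 4.7(3).* We leave equalities and inequalities unchanged. This is exact on admissible $k$-tuples. Indeed, distinct entries $a,b$ are either leaves of the same terminal node or subject to the Separation Lemma, and in both cases $\hat a\ne\hat b$.

For a radius $\rho$ in group $g$, we translate
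$$d(x,y)\le\rho\quad\text{into}\quad\delta_g(x,y)\le\rho+6\Delta_g,\qquad\qquad d(x,y)\ge\rho\quad\text{into}\quad\delta_g(x,y)\ge\rho.$$
Both conditions depend only on which ancestors are shared and on a bounded number of labels with bounded range. They are therefore expressed by first-order formulae of bounded length.

Abbreviate $d=d(\hat a,\hat b)$ and $\delta=\delta_g(a,b)$, and note that $\rho\le R_g$ and $6\Delta_g\le\varepsilon\rho/2$.

For the upper bound, $d\le\rho$ implies $\delta\le\rho+6\Delta_g$ by Lemma 4.11. This in turn implies $d\le\delta\le(1+\varepsilon)\rho$.

For the lower bound, $d\ge\rho$ implies $\delta\ge\rho$. If $\delta\ge\rho$, then either $d>R_g\ge\rho$, or Lemma 4.11 gives
$$d\ge\delta-6\Delta_g\ge(1-\varepsilon/2)\rho\ge\rho/(1+\varepsilon).$$
In each case, the literal has value at most $1+\varepsilon$. ∎

This completes the proof of Proposition 4.7, and with it that of Theorem 4.1.

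## 5 Metric Baker Problems

Applying Theorem 4.1 to the first two sentences of Example 2.3 answers the question of Filtser and Le.

**Corollary 5.1.** *Fix $h$. Given a $K_h$-minor-free graph with edge lengths and non-negative vertex weights, a radius $\rho$ and $\varepsilon\in(0,1)$, one can compute deterministically, in time $f(\varepsilon)\cdot N^{O(1)}$,*

- *a $(1+\varepsilon)\rho$-dominating set whose weight is at most $1+\varepsilon$ times the minimum weight of a $\rho$-dominating set, and*
- *a $(1-\varepsilon)\rho$-independent set whose weight is at least $1-\varepsilon$ times the maximum weight of a $\rho$-independent set.*

The semiring value itself can also serve as the objective.

**Corollary 5.2.** *Fix $h$, and let $\varphi$ be a metric sentence with $\mathcal Y=\varnothing$. Given a $K_h$-minor-free instance and a budget $B\ge0$, one can compute, in time $f(\varphi,\varepsilon)\cdot N^{O(1)}$, a solution $S$ with*
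$$\operatorname{cost}(S)\le(1+\varepsilon)B\qquad\text{and}\qquad[\![\varphi]\!]_S\le(1+\varepsilon)\min\{[\![\varphi]\!]_{S^*}:\operatorname{cost}(S^*)\le B\}.$$

*Proof.* Every stretch is $0$, $\infty$, or one of the polynomially many positive finite values of distance literals. Let $s$ range over these values and one further number $s_0>0$ such that $(1+\varepsilon)s_0$ is smaller than all of them. For each $s$, apply Theorem 4.1 with upper bounds $\rho$ replaced by $s\rho$ and lower bounds $\rho$ replaced by $\rho/s$. This uses at most $2q$ radii and divides every stretch by $s$.

Among the empty solution and all returned solutions of cost at most $(1+\varepsilon)B$, output one of least original stretch. If the optimum is positive and finite, the run where $s$ equals the optimum proves the claim. If it is $0$, the run for $s_0$ does. If it is $\infty$, there is nothing to show. ∎

For the domination sentence with unit weights, this gives an efficient scheme for the $B$-centre problem that opens at most $(1+\varepsilon)B$ centres. It extends the planar results of [12, 15] to all classes with an excluded minor.

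We finally note that, for unit lengths and $\varepsilon<1$, adjacency and non-adjacency can be expressed by the literals $d(x,y)\le1$ and $d(x,y)\ge2$ together with equality. A stretch of $1+\varepsilon$ does not change their meaning. So Theorem 4.1 also contains the approximation schemes of [9], with exactly feasible solutions.

## 6 Conclusion

On graphs with an excluded minor, Baker's technique retains its full first-order scope in the presence of edge lengths, provided that distances may be slightly relaxed. The absence of negation enters the proof twice. It allows different copies of a vertex to disagree about membership in the solution, and it allows different branches of the tree to use different estimates for the same distance. The idempotence of minima and maxima ensures that the copies themselves do no harm.

Several questions remain. Our function $f$ grows very quickly, and for the two problems of Corollary 5.1 one would like a single-exponential dependence on $1/\varepsilon$. The Clustering Lemma needs a fixed number of radii, so we do not cover sentences in which every vertex has a radius of its own. Finally, Proposition 3.1 excludes a meta-theorem with exact distances, but it leaves open whether weighted $\rho$-dominating set itself has a PTAS with exact radius.
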